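\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\def\GL{\mathsf{GL}}
\def\SL{\mathsf{SL}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cJ{\mathcal{J}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\cg{\mathfrak{g}}
\def\cp{\mathfrak{p}}
\def\bG{\mathbb{G}}
\def\bQ{\mathbb{Q}}
\def\bZ{\mathbb{Z}}
\def\eps{\varepsilon}

\begin{document}
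\title[The failure of Behrend's conjecture]{Sharp bounds for the failure of Behrend's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a version of Behrend's conjecture that holds for all reductive groups in every characteristic $p$: the canonical reduction of a $G$-bundle on a curve over a field $k$ is defined over $k^{1/q}$, where $q\leq 5$ is the $p$-part of the Dynkin index of $G$. For adjoint groups this is optimal on every curve of genus $g\geq 2$. We also show that the original conjecture can fail only if the Harder--Narasimhan type takes a value in $(0,(g-1)/p]$ on an explicit set of roots. Neither the interval nor the set of roots can be made smaller.
\end{abstract}
\maketitle

Over an imperfect field, the canonical reduction of a principal bundle on a curve may exist only after an inseparable extension. Behrend \cite{Behrend} conjectured a vanishing statement that would rule this out. Improving on Biswas and Holla \cite{BH}, Heinloth \cite{Heinloth} proved it for types $A,C$, for $B,D,G_2$ in characteristic $p\neq2$, for $F_4,E_6$ if $p>7$, for $E_7$ if $p>13$ and for $E_8$ if $p>31$. He also found a counterexample for $G_2$ with $p=2$, and Pauly \cite{Pauly} found counterexamples for orthogonal groups with $p=2$. In this article we make no assumption on $p$. We determine how inseparable the canonical reduction can be, and for which types of instability the conjecture can fail.

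We begin with some notation. Let $C$ be a smooth projective geometrically connected curve of genus $g$ over a field $k$ of characteristic $p>0$, and let $G$ be a connected reductive group over $k$. Over $\bar k$ choose a maximal torus and a Borel subgroup $T\subset B$, and let $\Phi$ be the root system. The \emph{type} of a bundle under a parabolic subgroup $P\supset T$, or under its Levi subgroup $L$, is the rational central cocharacter $\nu$ of $L$ such that $\langle\chi,\nu\rangle$ is the degree of the line bundle attached to $\chi$, for every character $\chi$ of $L$. A reduction $\cP_P$ of a $G$-bundle $\cP$ is \emph{canonical} if its Levi bundle $\cP_L$ is semistable and its type is positive on the roots of $R_u(P)$. Over $\bar k$ there is exactly one such reduction with $P\supset B$ \cite{Behrend}. Its type is the \emph{Harder--Narasimhan type} of $\cP$. We write $\cP(V)$ for the bundle associated with a representation $V$.

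\begin{conjecture}[Behrend]
The canonical reduction satisfies $H^0(C,\cP_P(\cg/\cp))=0$. Equivalently, it has no nontrivial deformation over $k[t]/t^2$ as a reduction of $\cP$.
\end{conjecture}

The \emph{comarks} of an irreducible root system are the coefficients of the coroot of the highest root in the basis of simple coroots. Their least common multiple is the Dynkin index. For simple $G$ let $q$ be its $p$-part, which is also the largest power of $p$ not exceeding the largest comark. Thus $q=1$ for $p\geq7$, and otherwise $q$ is given by the following table.
\[
\begin{array}{c|ccccc}
 & A_r,\ C_r & B_r\ (r\geq3),\ D_r\ (r\geq4),\ G_2 & F_4,\ E_6 & E_7 & E_8\\ \hline
p=2 & 1&2&2&4&4\\
p=3 & 1&1&3&3&3\\
p=5 & 1&1&1&1&5
\end{array}
\]
For general $G$ we take the maximum over the simple factors of $G_{\bar k}$.

\begin{theorem}\label{exponent}
\begin{enumerate}
\item If $k=\bar k$, every deformation of a canonical reduction over $k[t]/t^{q+1}$ is trivial modulo $t^2$.
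\item For arbitrary $k$ and any $G$-bundle $\cP$ on $C$, the canonical parabolic subgroup of $\Aut(\cP)_{\bar k}$ is defined over $k^{1/q}$.
\item Let $k=\bar k$, $g\geq2$, $q>1$, and let $G$ be adjoint. Then the canonical reduction of some $G$-bundle on $C$ has a deformation over $k[t]/t^q$ that is nontrivial modulo $t^2$. Moreover, there are a finitely generated extension $k_0/k$ and a $G$-bundle on $C_{k_0}$ whose canonical reduction is not defined over $k_0^{p/q}$.
\end{enumerate}
\end{theorem}

For $q=1$, part (1) is Behrend's conjecture. Our main concern is the case $q>1$. There one Frobenius extension of the base field always suffices, except for $E_7$ and $E_8$ in characteristic $2$, where two may be needed.

\begin{corollary}\label{families}
Let $S$ be a normal variety over $k=\bar k$, and let $\cP$ be a $G$-bundle on $C\times S$ of constant Harder--Narasimhan type. After pull-back by the $q$-th power Frobenius of $S$, it has a reduction that is canonical on every fibre.
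\end{corollary}

The second result locates the counterexamples. Let $L$ be a standard Levi subgroup and $\alpha\notin\Phi_L$ a positive root. The positive roots in $\Phi_\alpha:=\Phi\cap(\bQ\Phi_L+\bQ\alpha)$ have a base consisting of the simple roots of $L$ and one further root. Let $n(\alpha)$ be the comark of that root in its irreducible component. We call $\alpha$ \emph{critical for $L$} if it is long in this component and
\[
n(\alpha)\geq p,\qquad (p,n(\alpha))\neq(5,6).
\]
In a simply laced system all roots count as long.

\begin{theorem}\label{strata}
Let $k=\bar k$, and let $\nu$ be a dominant rational cocharacter with centraliser $L$.
\begin{enumerate}
\item Suppose that no root $\alpha$ critical for $L$ satisfies $\langle\alpha,\nu\rangle\leq 1/p$. Then on every curve of genus $g\geq2$, Behrend's conjecture holds for all $G$-bundles of Harder--Narasimhan type $(g-1)\nu$.
\item Suppose that such a root exists. Then there is an integer $N>0$ such that every curve of genus $g\geq2$ with $N\mid g-1$ carries a counterexample of Harder--Narasimhan type $(g-1)\nu$.
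\end{enumerate}
\end{theorem}

For $g\leq1$ the conjecture is known (\cite{Langer}, Proposition 3.2 and Corollary 6.4). So it holds for a given parabolic subgroup on all curves if and only if there is no critical root. For example, for $E_8$ in characteristic $5$ it fails for just one of the $256$ standard parabolic subgroups, the one with Levi type $A_4\times A_3$.

The bounds in \cite{BH,Heinloth} come from proving that the subquotients of $\cP_P(\cg/\cp)$ are semistable, which is false for small $p$. We study instead the infinitesimal group of sections of the opposite unipotent radical. Its equations have small degree, which bounds its height. The constant $(g-1)/p$ appears because an obstruction class is killed by Frobenius, and $F_*\cO_C/\cO_C$ is semistable of slope $g-1$.

In Section \ref{reduction} we reduce to simply laced groups. Section \ref{deformations} proves the first two parts of Theorem \ref{exponent} and the corollary, and Section \ref{slopes} proves the first part of Theorem \ref{strata}. The examples showing that both theorems are sharp are constructed in Section \ref{examples}.

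\section{Reduction to the case of simply laced groups}\label{reduction}

From now on $k$ is algebraically closed unless we say otherwise. We put $K=k(C)$, denote the absolute Frobenius of $C$ by $F$, and number simple roots as in \cite{Bourbaki}. For a rational cocharacter $\nu$, let $P(\nu)$ be the parabolic subgroup whose roots are nonnegative on $\nu$.

Semistability and canonical reductions are compatible with products, with finite separable covers of $C$ (\cite{Behrend}, Corollary 7.4) and with central quotients (\cite{Langer}, Proposition 2.10). Bundles under connected reductive groups are trivial over $K$, and they lift along central extensions by tori because $H^2(C,\bG_m)=0$. A bundle of type $\nu$ is semistable if and only if every reduction to a parabolic subgroup $Q$, of type $\nu'$ say, satisfies
\begin{equation}\label{ss}
\langle\chi,\nu'\rangle\leq\langle\chi,\nu\rangle\quad\text{for all dominant characters $\chi$ of $Q$.}
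\end{equation}
We need two standard consequences of the uniqueness of the canonical reduction.

\begin{lemma}\label{levi}
Let $M\supset T$ be a Levi subgroup and $\cP_M$ a semistable bundle of type $\nu$. Then the induced $P(\nu)$-bundle is a canonical reduction of the induced $G$-bundle.
\end{lemma}
\begin{proof}
We must show that the induced $Z_G(\nu)$-bundle is semistable, so we may assume that $\nu$ is central in $G$. Suppose that the canonical reduction is a reduction to $Q$. It is invariant under the central torus of $M$, which acts by automorphisms. The fixed locus of this torus in $G/Q$ is a disjoint union of varieties $M/(M\cap Q')$, with $Q'\supset T$ conjugate to $Q$. So the canonical reduction comes from a reduction of $\cP_M$ to some $M\cap Q'$. By \eqref{ss}, the line bundle attached to $\chi=\det\Lie(Q')$ has degree at most $\langle\chi,\nu\rangle=0$. Hence $Q=G$.
\end{proof}

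An adjoint group $G$ of type $B_r$, $C_r$, $F_4$ or $G_2$ is the connected fixed group of a pinned automorphism $\gamma$ of the adjoint group $\tilde G$ of type $D_{r+1}$, $A_{2r-1}$, $E_6$ or $D_4$ respectively (see \cite{Steinberg}). The simple coroots of $G$ are the sums over the $\gamma$-orbits of simple coroots of $\tilde G$. The comark of a node of $G$ equals that of each node in the corresponding orbit, so $G$ and $\tilde G$ have the same $q$. Standard parabolic subgroups $P\subset G$ correspond to $\gamma$-stable ones $\tilde P\subset\tilde G$. The map $G/P\to\tilde G/\tilde P$ is a closed immersion, and by the Bruhat decomposition its image is the set of fixed points.

\begin{lemma}\label{folding}
The canonical reduction of a $G$-bundle induces the canonical reduction of the induced $\tilde G$-bundle, and the two have the same type.
\end{lemma}
\begin{proof}
By uniqueness, the canonical reduction of the $\tilde G$-bundle, its parabolic subgroup $\tilde P$ and its type are all $\gamma$-invariant. As $C$ is reduced, this reduction is induced by a reduction to $P$, which has the same type. Any further parabolic reduction of its Levi bundle induces a reduction, of the same type, of the Levi bundle for $\tilde P$. Up to multiples, dominant characters extend to dominant $\gamma$-invariant characters. So \eqref{ss} holds, and the reduction to $P$ is canonical.
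\end{proof}

\section{Deformations of the canonical reduction}\label{deformations}

Let $G$ be simple and adjoint, and let $Q\supset B$ be the maximal parabolic subgroup attached to a node, with Levi subgroup $M$. Let $\lambda$ be the \emph{negative} of the corresponding fundamental coweight. It defines a grading
\[
\cg=\bigoplus_{i=-n}^n\cg_i,\qquad \Lie(Q)=\bigoplus_{i\leq0}\cg_i.
\]
Here $n\leq6$, and if $G$ is simply laced then $n$ is the comark of the node. Let $U_i$ be generated by the root groups of degree $\geq i$, and put $U=U_1$. Then $U_i/U_{i+1}\cong\cg_i$ as $M$-modules \cite{ABS}. We grade $k[U]$ so that the coordinate of a root group of degree $i$ has degree $i$.

For an $M$-bundle $\cP_M$ put $\cV_i=\cP_M(\cg_i)$, and define group functors on $k$-algebras by
\[
H_i(A)=H^0\bigl(C_A,\ \cP_M\times^M(U/U_{i+1})\bigr),\qquad H=H_n.
\]
The group $\bG_m$ acts on them through $\lambda$, and $\Lie(H_i)=\bigoplus_{j=1}^i H^0(C,\cV_j)$.

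We call $\cP_M$ \emph{admissible} if the canonical reduction of the induced $G$-bundle refines the induced $Q$-bundle. This holds if $\cP_M$ is semistable of type $-\delta\lambda$ with $\delta>0$. More generally it holds if $\cP_M$ is obtained from a canonical reduction to some $P\subset Q$ by the map $P\to M$.

\begin{lemma}\label{hopf}
Each $H_i$ is an affine group scheme. As a graded algebra, $k[H_i]$ is a finite tensor product of algebras $k[y]$ and $k[y]/y^r$, where $\deg y>0$, $r>1$ is a power of $p$, and
\[
r\deg y\leq i.
\]
If $\cP_M$ is admissible then $H(k)=1$, so $k[H]$ has no factor $k[y]$.
\end{lemma}
\begin{proof}
The obstruction to lifting a section is an equivariant morphism $H_{i-1}\to H^1(C,\cV_i)$. Over its zero scheme, $H_i$ is an equivariant torsor under $H^0(C,\cV_i)$. This torsor is equivariantly trivial, since the base is affine and $\bG_m$ is linearly reductive. By induction $k[H_i]$ has a finite presentation by homogeneous generators and relations of degrees between $1$ and $i$. Eliminating superfluous generators, we see that the same holds for a minimal presentation.

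By Borel's theorem (\cite{MM}, Theorem 7.11, applied after doubling degrees), a connected graded commutative Hopf algebra of finite type over a perfect field is a tensor product of algebras $k[y]$ and $k[y]/y^{p^e}$. The relations $y^r$ give a minimal presentation, so their degrees are at most $i$.

An element of $H(k)$ is an automorphism of the induced $G$-bundle. If $\cP_M$ is admissible, it must preserve the $Q$-reduction. Since $U\cap Q=1$, it is trivial.
\end{proof}

To pass to bundles that are not induced from $M$, we rescale a deformation by $\lambda$. A similar degeneration is used in the Langton-type argument of \cite{semistable}.

\begin{proposition}\label{jets}
Let $\cP_Q$ be obtained from a canonical reduction to $P\subset Q$. Suppose that the reduction $\cP_Q$ has a deformation over $k[t]/t^N$, $N\geq2$, that is nontrivial modulo $t^2$. Then $N$ is at most the largest power of $p$ not exceeding $n$. In particular $n\geq p$.
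\end{proposition}
\begin{proof}
Trivialise $\cP_Q$ on an \'etale cover by finitely many affines $C_a$, and view $U$ as an open neighbourhood of the base point of $G/Q$. The deformation is given by points $u_a\in U(\cO(C_a)[t]/t^N)$ that are trivial modulo $t$. Put
\[
\rho=\min\frac{\ord_t x(u_a)}{\deg x},
\]
where the minimum is over all $a$ and all root coordinates $x$ with $x(u_a)\neq0$. Some coordinate has order one, so $0<\rho\leq1$. For homogeneous $f\in k[U]$, the element $f(u_a)$ has no terms of order less than $\rho\deg f$. Taking the term of order exactly $\rho\deg f$ is therefore a ring homomorphism, and defines a point $\bar u_a\in U(\cO(C_a)[t]/t^N)$.

The group $Q$ acts on the formal completion of $U\subset G/Q$ at the base point. If $h\in Q$ has Levi part $m$, then $\lambda(c)^{-1}h\lambda(c)\to m$ as $c\to0$. Hence
\[
f(h\cdot u)=f(mum^{-1})+(\text{terms of degree}>\deg f).
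\]
It follows that the $\bar u_a$ glue to a nontrivial point $\bar u\in H(k[t]/t^N)$, where $H$ is formed with the admissible bundle $\cP_M=\cP_Q/R_u(Q)$. By construction, $\bar u$ sends an element of $k[H]$ of degree $d$ to a scalar multiple of $t^{\rho d}$, or to zero if $\rho d\notin\bZ$.

Choose a generator $y$ as in Lemma \ref{hopf} with $y(\bar u)\neq0$. Let $d$ be its degree and $y^r=0$ its relation. Then
\[
N\leq r\rho d,\qquad rd\leq n\leq6.
\]
If $\rho d=1$ we are done. If $\rho=1$, then $\bar u$ is nontrivial modulo $t^2$, so we can choose $y$ with $\rho d=1$. In the remaining case $2\leq\rho d<d$. This forces $r=p=2$, $d=3$, $n=6$ and $\rho d=2$. So $N\leq4$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exponent}, parts (1) and (2)]
For (1) we may assume that $G$ is simple and adjoint, and by Lemma \ref{folding} that it is simply laced. The variety $G/P$ embeds into the product of the $G/Q$ with $Q\supset P$ maximal. So a deformation that is nontrivial modulo $t^2$ remains so for some $Q$, and Proposition \ref{jets} applies.

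For (2), let $Z$ be the $k$-scheme parametrising parabolic subgroup schemes of $\Aut(\cP)$. By uniqueness, the canonical one lies over a closed point of $Z$ whose residue field $k'$ is purely inseparable over $k$. By the structure theorem for such extensions \cite{Rasala},
\[
k'\otimes_k\bar k\cong\bar k[t_1,\dots,t_m]/(t_1^{r_1},\dots,t_m^{r_m})
\]
with $r_j$ powers of $p$. The spectrum of this ring is a closed subscheme of $Z_{\bar k}$ supported at the canonical point, so (1) gives $r_j\leq q$ for all $j$. Thus the $q$-th power of any element of $k'\otimes1$ lies in $1\otimes\bar k$, and hence in $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{families}]
The scheme $S'$ of fibrewise canonical reductions is finite, radicial and surjective over $S$ (\cite{Schieder}, Theorem 2.3.3). By part (2), the function field of $S'_{\rm red}$ lies in $k(S)^{1/q}$. So the normalisation of $S$ in $k(S)^{1/q}$, which is the $q$-th power Frobenius, factors through $S'$.
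\end{proof}

\begin{remark}
Parts (1) and (2) also hold for reductive group schemes over $C$. Indeed (1) can be checked on a finite separable cover over which the group scheme is an inner form (see \cite{Heinloth}, Section 1), and the deduction of (2) is unchanged.
\end{remark}

\section{The slope argument}\label{slopes}

From now on $g\geq2$, and we put
\[
\eps=\frac{g-1}{p},\qquad \cR=F_*\cO_C,\qquad \cB=\cR/\cO_C.
\]
The bundle $\cB$ is semistable of slope $g-1$ \cite{Raynaud}. The functor $F_*$ preserves semistability \cite{MP}, and $\mu(F^r_*V)=p^{-r}\mu(V)+(1-p^{-r})(g-1)$. Hence $F^r_*\cO_C/\cO_C$, which is filtered by the bundles $F^j_*\cB$, is semistable of slope $g-1$.

For a semistable vector bundle $V$ we set
\[
\iota(V)=\sup_r\ p^{-r}\mu_{\max}(F^{r*}V)-\mu(V).
\]

\begin{lemma}\label{vector}
Let $V,W,X$ be semistable vector bundles.
\begin{enumerate}
\item We have $p^{-r}\mu_{\max}(F^{r*}V)-\mu(V)\leq(1-p^{-r})(g-1)$.
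\item If $V$ has rank $2$, then $\iota(V)\leq\eps$. If $p=3$ and $V$ has rank at most $4$, then $\iota(V)\leq2\eps$.
\item If $H^0(C,V\otimes W\otimes X)\neq0$, then $\mu(V)+\mu(W)+\mu(X)\geq-\iota(V)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $V'\subset F^{r*}V$ is the maximal destabilising subbundle, adjunction gives a nonzero map $V^\vee\to F^r_*(V'^\vee)$ of semistable bundles. Now compare slopes.

(2) If $F^*V$ is semistable then $\iota(V)=\iota(F^*V)/p$, so we may assume that it is unstable. Let $W_j$ be its Harder--Narasimhan factors, and put $x_j=(\mu(W_j)/p-\mu(V))/\eps$. Then
\[
\iota(V)\leq\max_j\bigl(x_j\eps+\iota(W_j)/p\bigr).
\]
Consecutive slopes $\mu(W_j)$ differ by at most $2g-2$, since no proper step of the filtration is preserved by the canonical connection \cite{SB,Sun}. So consecutive $x_j$ differ by at most $2$, and their mean, weighted by rank, is zero. In rank $2$ this gives $x_j\leq1$.

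Let $p=3$. Then $x_j\leq2$ by (1), which deals with factors of rank one. If $V$ has rank $3$, a factor of rank $2$ contributes at most $(\frac23+\frac13)\eps$. If $V$ has rank $4$, factors of rank $2$ and $3$ contribute at most $(\frac32+\frac13)\eps$ and $(\frac12+\frac23)\eps$ respectively.

(3) Take a rational number $a>\mu(V)+\iota(V)$. On a separable cover of suitable degree $d$, choose a line bundle $\cN$ of degree $ad$ and put $V'=V^\vee\otimes\cN$. Then $\mu_{\min}(F^{r*}V')\to\infty$. So for large $r$ the bundle $V'^\vee\otimes F^{r*}V'$ is globally generated, and there is a generic isomorphism $\phi\colon V'\to F^{r*}V'$.

The equation $F^{r*}v=\phi(v)$ reads locally $v_i^{p^r}=\sum\phi_{ij}v_j$. It defines a subscheme of $V'$ that is finite and generically \'etale over the curve. By Lang's theorem its geometric generic points span the fibre. After a further separable cover, $V'$ is therefore generically generated by global sections. The given map $V^\vee\to W\otimes X$ then yields a nonzero map $\cN^{-1}\otimes W^\vee\to X$ of semistable bundles. Hence $a+\mu(W)+\mu(X)\geq0$.
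\end{proof}

\begin{proposition}\label{bound}
Let $G$ be simply laced, $L\supset T$ a Levi subgroup and $\cP_L$ a semistable bundle of type $\nu$. Let $\beta\neq0$ be a weight of the central torus of $L$ on $\cg$, with weight space $\cg_\beta$. If $H^0(C,\cP_L(\cg_\beta))\neq0$, then $\langle\beta,\nu\rangle\geq-\eps$.
\end{proposition}
\begin{proof}
Take a counterexample with $\dim G$ minimal. The roots restricting to $\bZ\beta$ define a reductive subgroup containing $L$, which must be $G$. By minimality $G$ is also simple and adjoint. For a suitable choice of $B$ we are therefore in the setting of Section \ref{deformations}, with
\[
M=L,\qquad \nu=-\delta\lambda,\qquad \delta>\eps,\qquad 0\neq e\in H^0(C,\cV_1).
\]
Lemma \ref{hopf} gives $n\geq p$. For $i\geq2$ the roots of degree divisible by $i$ define a proper subgroup, so $H^0(C,\cV_i)=0$.

We identify rational characters and cocharacters of $T$ by the invariant form with $(\alpha,\alpha)=2$. A trivialisation of $\cP_L$ over $K$ turns $e$ into an element of $\cg_1\otimes K$. Its \emph{support} is the set of roots occurring in it. Changing the trivialisation moves $e$ by $L(K)$.

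\smallskip
\emph{Step 1: For no trivialisation is there a vector $\tau\perp\lambda$ that is positive on the support of $e$.}

We adapt the argument of Kempf \cite{Kempf} and Ramanan--Ramanathan \cite{RR}, optimising over $K$ instead of $\bar K$. For each trivialisation let $\sigma$ be the shortest vector with $(\alpha,\sigma)\geq1$ on the support, and choose a trivialisation for which $|\sigma|$ is minimal. Suppose that some $\tau$ exists. After scaling we may assume $(\alpha,\tau)\geq1$ on the corresponding support. Comparing with $(1-\eta)\lambda+\eta\tau$ for small $\eta>0$ gives $|\sigma|<|\lambda|$, so $\sigma\neq\lambda$.

The trivialisation defines a reduction of $\cP_L$ to $L\cap P(\sigma)$ over $K$, which extends to $C$. Take the canonical reduction of the associated $Z_L(\sigma)$-bundle, with Levi bundle $\cP_{L'}$ of type $\nu'$. Changing the trivialisation by $Z_L(\sigma)(K)$ does not change $\sigma$, so we may assume that it defines this further reduction as well.

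Let $\Sigma$ be the set of roots in the support with $(\alpha,\sigma)=1$. Since $\sigma$ is shortest, $\sigma=\sum_{\alpha\in\Sigma}c_\alpha\alpha$ with $c_\alpha\geq0$. Consequently $\sum c_\alpha=|\sigma|^2=(\sigma,\lambda)$.

Choose $\alpha\in\Sigma$ with $(\alpha,\nu')$ minimal, and let $\beta'$ be its restriction to the central torus of $L'$. Taking the lowest term of $e$ first for $\sigma$ and then for $\nu'$ gives a nonzero section of $\cP_{L'}(\cg_{\beta'})$. The space $\cg_{\beta'}$ lies in the Lie algebra of the proper Levi subgroup $Z_G(\sigma-\lambda)$, so $(\alpha,\nu')\geq-\eps$ by the minimality of $G$. With \eqref{ss} we get
\[
-\eps|\sigma|^2\leq(\sigma,\nu')\leq(\sigma,\nu)=-\delta|\sigma|^2,
\]
a contradiction.

\smallskip
\emph{Step 2: It is impossible that $n=p$ and $\cV_p$ is semistable.}

Suppose that both hold. By Lemma \ref{hopf} the group $H_{p-1}$ is smooth. The map $H_{p-1}\to H_1$ is surjective on Lie algebras, so $e$ lifts to some $u\in H_{p-1}(k)$. Since $H(k)=1$, the obstruction $\xi\in H^1(C,\cV_p)$ to lifting $u$ further is nonzero.

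By \cite{Langer}, Theorem 5.1, there is an $r$ such that the canonical reduction of $F^{r*}\cP_L$ has a strongly semistable Levi bundle. Let $\nu'$ be its type. By \cite{RR}, Theorem 3.23, the weights of $\nu'$ filter each $F^{r*}\cV_i$ with semistable quotients, whose slopes are these weights. As $\mu(\cV_p)=-p\delta<1-g$, Lemma \ref{vector}(1) shows that all weights of $\nu'$ on $\cg_p$ are negative. Thus $U^+=U\cap P(\nu')$ embeds into $U/U_p$.

The section $F^{r*}u$ lies in the bundle associated with $U^+$. Indeed, if this holds modulo $U_i$, the obstruction modulo $U_{i+1}$ is a section of the bundle associated with $\cg_i/(\cg_i\cap\Lie U^+)$, and that bundle has only negative slopes. So $F^{r*}u$ lifts to $U$, that is, $F^{r*}\xi=0$.

The cohomology sequence of $\cV_p\to\cV_p\otimes F^r_*\cO_C$ now gives a nonzero map
\[
\cV_p^\vee\longrightarrow F^r_*\cO_C/\cO_C
\]
of semistable bundles. Hence $p\delta\leq g-1$, a contradiction.

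\smallskip
\emph{Step 3: The case $p>2$.}

The nodes with $n=p$ are $(E_6,4)$, $(E_7,3)$, $(E_7,5)$, $(E_8,2)$, $(E_8,7)$ for $p=3$, and $(E_8,5)$ for $p=5$. In each case $\cg_p$ is the standard representation of a factor of $L$ of type $A$, or its dual. So $\cV_p$ is semistable, and Step 2 applies.

The nodes with $n>p$ are listed below, where $V_m$ denotes a semistable bundle of rank $m$. We have $p=3$, except that $p=5$ is also possible for $(E_8,4)$.
\[
\begin{array}{c|c}
\text{node}&\cV_1\\ \hline
(E_7,4)&V_2\otimes V_3\otimes V_4\\
(E_8,3)&V_2\otimes\Lambda^2V_7\subset V_2\otimes V_7\otimes V_7\\
(E_8,4)&V_2\otimes V_3\otimes V_5\\
(E_8,5)&V_4\otimes\Lambda^2V_5\\
(E_8,6)&V_3\otimes(\text{half-spin bundle for }D_5)
\end{array}
\]
In the first three cases Lemma \ref{vector} gives $\delta\leq\iota(V_2)\leq\eps$.

In the last two write $\cV_1=V\otimes S$, with $V$ of rank $4$ or $3$, and view $e$ as a map $V^\vee\to S$. The cone of highest weight vectors in $S$ is the zero set of a quadratic map $\kappa\colon S\to X$, where $\mu(X)=2\mu(S)$. Here $X$ is $\Lambda^4V_5$, or a twist of the orthogonal bundle of rank $10$. It is semistable, in the second case by Ramanan's result (\cite{Heinloth}, Proposition 1).

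If $\kappa\circ e\neq0$, its polarisation is a nonzero section of $V\otimes V\otimes X$. Lemma \ref{vector} then gives $2\delta\leq\iota(V)\leq2\eps$.

If $\kappa\circ e=0$, the generic image of $e$ is a linear subspace of the cone. Using $L(K)$ we may assume that it contains the line of highest weight $\varpi$. It then lies in the tangent space to the cone along that line. The weights of this tangent space are $\varpi$ and the $\varpi-\alpha$ with $(\varpi,\alpha)=1$. Since $|\varpi|^2$ equals $\frac65$ or $\frac54$, the vector $\tau=\varpi$ is positive on all of them. This contradicts Step 1.

\smallskip
\emph{Step 4: The case $p=2$.}

The square $e^{[2]}$ in the restricted Lie algebra is a section of $\cV_2$, so it vanishes. We use this to put $e$ in normal form over $K$. Choose $\alpha$ in the support and decompose $e=ce_\alpha+e_{(1)}+e_{(0)}+e_{(-1)}$ according to the weights of $\alpha^\vee$. Using the root groups of $L$ for the roots $\alpha'-\alpha$, where $\alpha'$ occurs in $e_{(1)}$, we can arrange $e_{(1)}=0$. The weight one part of $e^{[2]}$ is then $[ce_\alpha,e_{(-1)}]$. Hence $e_{(-1)}=0$, and $e_{(0)}^{[2]}=0$. Continuing in the root system $\alpha^\perp$, whose root groups fix $e_\alpha$, we reach
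\[
e=\sum_{j=1}^m c_je_{\beta_j},\qquad c_j\in K^*,\qquad(\beta_i,\beta_j)=0\ \text{ for }i\neq j.
\]
The vector $\sigma=\frac12\sum\beta_j$ equals $\lambda$. For otherwise $(\sigma,\lambda)=|\sigma|^2<|\lambda|^2$, and $\tau=|\lambda|^2\sigma-|\sigma|^2\lambda$ contradicts Step 1.

A root $\gamma$ of degree $d\geq2$ satisfies $\sum(\gamma,\beta_j)=2d$ and $\sum(\gamma,\beta_j)^2\leq4$. So $d=2$ and $\gamma=\frac12\sum_{j\in I(\gamma)}\beta_j$ for a set $I(\gamma)$ of four indices. In particular $n=2$. By Step 2, $\cV_2$ is not a line bundle. The roots of degree $2$ form one orbit under the Weyl group of $L$ \cite{ABS}, so there are two of them with $(\gamma,\gamma')=1$. Then $I(\gamma)$ and $I(\gamma')$ have two common elements. We renumber so that $I(\gamma)=\{1,2,3,4\}$, $2\in I(\gamma')$ and $3\notin I(\gamma')$. Put $c(\gamma)=\prod_{j\in I(\gamma)}c_j$, and likewise for $\gamma'$.

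The roots in the span of $\beta_1,\dots,\beta_4$ form a system of type $D_4$. Those of degree zero give a homomorphism $\SL_2^3\to L$, whose image fixes $e_{\beta_j}$ for $j>4$. Those of degree one span the representation $K^2\otimes K^2\otimes K^2$, in which the first four terms of $e$ are
\[
c_1e_{111}+c_2e_{122}+c_3e_{212}+c_4e_{221}.
\]
The two slices of this tensor along the third factor are $A$ and $JA$, where
\[
A=\begin{pmatrix}c_1&0\\0&c_4\end{pmatrix},\qquad
JA=\begin{pmatrix}0&c_2\\c_3&0\end{pmatrix},\qquad
J^2=\frac{c_2c_3}{c_1c_4}.
\]

Suppose first that $c(\gamma)$ is a square. Then $J$ is the sum of a scalar and a nilpotent matrix. So $\SL_2^3(K)$ moves the tensor into the span of $e_{111},e_{221},e_{122}$, and some cocharacter $\tau_1$ of $\SL_2^3$ has weight one on these three vectors. For small $\eta>0$ the vector $\tau_1+\eta(\lambda-\frac12|\lambda|^2\gamma)$ is orthogonal to $\lambda$ and positive on the whole support. This contradicts Step 1.

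Suppose now that $c(\gamma)$ is not a square. The subfield of squares has index two in $K$, so every $a\in K^*$ is the determinant $x^2+y^2J^2$ of some $h=x+yJ$. The transformation $Y\mapsto hYA^{-1}h^{-1}A$ fixes both slices, and its two factors have determinants $a$ and $a^{-1}$. Therefore $\mathrm{diag}(a,1)\otimes\mathrm{diag}(a^{-1},1)\otimes1$ has the same effect on our tensor as some element of $\SL_2^3(K)$. That element replaces $(c_2,c_3)$ by $(ac_2,a^{-1}c_3)$ and keeps all the other $c_j$. For suitable $a$ it makes $c(\gamma')$ a square, and the previous paragraph applies to $\gamma'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strata}, part (1)]
Suppose that $H^0(C,\cP_P(\cg/\cp))\neq0$. The module $\cg/\cp$ is filtered by weight spaces $\cg_\beta$ for the central torus of $L$, so some $\cP_L(\cg_\beta)$ has a nonzero section. We replace $G$ by the relevant simple adjoint factor of the Levi subgroup with root system $\Phi_\alpha$, where $-\alpha$ occurs in $\cg_\beta$. Then $L$ is the maximal Levi subgroup attached to a simple root $\alpha_0$, and $H^0(C,\cV_i)\neq0$ for some $i\geq1$. Lemma \ref{folding} and Propositions \ref{jets} and \ref{bound} give
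\[
n(\alpha_0)\geq p,\qquad i\langle\alpha_0,\nu\rangle\leq1/p.
\]

If $(p,n(\alpha_0))=(5,6)$, then $i=1$ by Lemma \ref{hopf}, and $\cV_1=V_2\otimes V_3\otimes V_5$. The bundle $V_2\otimes V_3$ comes from a representation of height $3<5$, so it is semistable (\cite{IMP}, Theorem 3.1). As $\mu(\cV_1)<0$, there is no nonzero map $V_5^\vee\to V_2\otimes V_3$. So this case does not occur.

If $\alpha_0$ is long, it is thus a critical root with $\langle\alpha_0,\nu\rangle\leq1/p$. The only short simple root with comark greater than one is $\alpha_3$ in $F_4$. There $\cV_1=V_3\otimes V_2$ has no sections, so $i\geq2$. The long root $\alpha_2+2\alpha_3$ is then critical and satisfies the inequality.
\end{proof}

\section{The counterexamples}\label{examples}

We keep the notation of Section \ref{deformations}, with $M=L$. The centre of $L$ is $\lambda(\bG_m)$, which acts faithfully on $\cg_1$. So if all simple factors of $L$ have type $A$, the natural action of the corresponding product of general linear groups on $\cg_1$ comes from a homomorphism to $L$. In this way a tuple of semistable vector bundles defines a semistable $L$-bundle.

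The examples for $p=2$ in the next lemma are essentially those of Heinloth \cite{Heinloth} and Pauly \cite{Pauly}.

\begin{lemma}\label{basic}
Let $G$ be adjoint, and consider the nodes
\[
\begin{array}{ll}
p=2:&(G_2,2),\ (B_3,2),\ (D_4,2),\\
p=3:&(F_4,2),\ (E_6,4),\\
p=5:&(E_8,5).
\end{array}
\]
On every curve of genus $g\geq2$ there is a semistable $L$-bundle of type $-\eps\lambda$ with $H^0(C,\cV_1)\neq0$.
\end{lemma}
\begin{proof}
We have $\mu(\cR)=(p-1)\eps$ and $\mu(\cB)=p\eps$. For $D_4$ and $E_6$ we can take
\[
\cV_1=\cB\otimes(\cR^\vee)^{\otimes3}\quad(p=2),\qquad
\cV_1=\cB\otimes(\cR^\vee)^{\otimes2}\quad(p=3).
\]
Both have slope $-\eps$. Multiplication in $\cR$, followed by the projection to $\cB$, is a nonzero section.

The diagram automorphisms act by permuting the factors $\cR^\vee$, and the section is symmetric. The invariants in $\cg_1$ are spanned by the orbit sums of root vectors, so they form the degree one part for the fixed group. Hence the bundle and the section come from $G_2$, $B_3$ or $F_4$. Semistability follows from Lemma \ref{folding}.

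For $E_8$ choose a line bundle $\theta$ with $\theta^2\cong\Omega_C$. The bundle $V=F_*(\theta^{-1})$ has rank $5$ and slope $3\eps$, so $\cV_1=\cB\otimes\Lambda^2V^\vee$ has slope $-\eps$. The Wronskian $f\wedge h\mapsto f\,dh-h\,df$ defines a map
\[
\Lambda^2V\longrightarrow F_*(\theta^{-2}\otimes\Omega_C)=\cR\longrightarrow\cB.
\]
In a local coordinate $x$ and a compatible trivialisation of $\theta$, it sends $1\wedge x^2$ to $2x\neq0$.
\end{proof}

In these examples $k[H]$ has a relation $y^r=0$ with $r\geq p$. For $q=4$ we need a section that extends one step further.

\begin{lemma}\label{E7}
Let $p=2$ and let $G$ be adjoint of type $E_7$, with the node $4$. On every curve of genus $g\geq2$ there is a semistable $L$-bundle of type $-\frac{g-1}4\lambda$ such that $k[H]$ has a factor $k[y]/y^4$.
\end{lemma}
\begin{proof}
We first describe $U/U_3$. Write $\cg_1=\Hom(A,D\otimes W)$, where $A,D,W$ have dimensions $3,2,4$. Let
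\[
\kappa\colon D\otimes W=\Hom(D^\vee,W)\longrightarrow\Lambda^2D\otimes\Lambda^2W
\]
be the second exterior power, and let $\kappa(\ ,\ )$ be its polarisation. Let $U'$ consist of the pairs $(e,w)$, where $e\in\cg_1$ and $w\colon A\times A\to\Lambda^2D\otimes\Lambda^2W$ is bilinear with $w(a,a)=\kappa(e(a))$. This is a group under
\[
(e,w)(e',w')=\bigl(e+e',\ w+w'+\kappa(e(\cdot),e'(\cdot))\bigr).
\]
It is a central extension of $\cg_1$ by the $18$-dimensional space of alternating forms $w$, whose weights are the roots of degree $2$.

Each basis tensor $e_\alpha$ defines a subgroup $c\mapsto(ce_\alpha,0)$. Two of these subgroups commute unless the tensors differ in all three factors, and in that case the commutator is $cc'$ times the basis form of weight $\alpha+\alpha'$. These are the Chevalley relations in characteristic $2$, so we obtain an isomorphism $U/U_3\cong U'$ compatible with the torus. It is also compatible with the root groups of $L$. Indeed, if $e_\alpha$ and $e_{\alpha'}$ differ in only one factor, then $(ce_\alpha,0)(c'e_{\alpha'},0)=(ce_\alpha+c'e_{\alpha'},0)$, as the Chevalley relations require. Hence the isomorphism is equivariant for $\GL(A)\times\GL(D)\times\GL(W)$.

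Now consider the algebras $\cO_C\subset\cR\subset\cW:=F^2_*\cO_C$. The quotient $\cJ=\cW/\cR$ is an invertible $\cR$-module. Put
\[
\cA=\cW/\cO_C,\qquad \cD^\vee=\mathcal{H}om_{\cR}(\cJ,\cR).
\]
The bundles $\cA,\cD,\cW$ are semistable of ranks $3,2,4$; for $\cD$ this holds because $\cD^\vee$ is the direct image of a line bundle under $F$. Define $e\colon\cA\to\mathcal{H}om(\cD^\vee,\cW)$ by $e(f)(\phi)=\phi(f\bmod\cR)\in\cR\subset\cW$.

In a local coordinate $x$, write $f=r_0+r_1x$ with $r_i\in\cR$. Multiplication by $r_1$ on $\cR$ has determinant $r_1^2\in\cO_C$. So
\[
\kappa(e(f))=r_1^2\,\kappa(e(x)),\qquad 1\wedge f^2=r_1^2\,(1\wedge x^2).
\]
Here $\kappa(e(x))$ and $1\wedge x^2$ generate the line bundles $\Lambda^2\cD\otimes\Lambda^2\cR$ and $\Lambda^2\cR$. So locally there is a unique isomorphism $\Lambda^2\cD\cong\cO_C$ for which $\kappa(e(f))=1\wedge f^2$ for all $f$, and by uniqueness these isomorphisms glue. In particular
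\[
\mu(\cV_1)=-\mu(\cA)+\mu(\cW)=-(g-1)+\tfrac34(g-1)=-\tfrac14(g-1).
\]
The bilinear form
\[
w(f,h)=1\wedge fh+f\wedge h\ \in\Lambda^2\cW
\]
vanishes if $f$ or $h$ lies in $\cO_C$, so it is defined on $\cA$. It satisfies $w(f,f)=1\wedge f^2$. Thus $(e,w)\in H_2(k)$.

Lift $(e,w)$ locally to $U$ and conjugate by $\lambda(t)$. Modulo $t^3$ the result does not depend on the lift, so we get a point of $H(k[t]/t^3)$. Since $e\neq0$, it sends some generator $y$ of degree one to a nonzero multiple of $t$. So $y^2\neq0$, and by Lemma \ref{hopf} the relation on $y$ is $y^4=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exponent}, part (3)]
By the table defining $q$, the group $G$ has a Levi subgroup $G'$ with the same $q$ whose adjoint group occurs in Lemma \ref{basic} or \ref{E7}. Let $H$ be the group scheme of that example, so that $k[H]$ has a factor $k[y]/y^r$ with $r\geq q$. As $G$ is adjoint, the centre of $G'$ is a torus. So the example lifts to a semistable bundle, of type $\nu'$ say, under a maximal Levi subgroup of $G'$. Let $\cP$ be the induced $G$-bundle.

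By Lemma \ref{levi}, its canonical reduction is the induced $P(\nu')$-bundle. The group $H$ acts on $\cP$, and $U\cap P(\nu')=1$. So the orbit map embeds $H$ into the scheme $Z$ of parabolic reductions of $\cP$, with support at the canonical point. This gives the deformation over $k[t]/t^q$.

For the second assertion we twist, as Heinloth does with $\alpha_2$ in \cite{Heinloth}. Embed $H$ into some $\GL_m$, and put $k'=k(\GL_m)$ and $k_0=k(\GL_m/H)$. Then $\Spec k'$ is an $H$-torsor over $k_0$. Twisting $\cP$ by it gives a $G$-bundle on $C_{k_0}$, whose scheme of reductions is the twist of $Z$. The twist of the orbit $H\subset Z$ is the closed point $\Spec k'$, so $k'$ is the field of definition of the canonical reduction. Since $k'\otimes_{k_0}k'\cong k'\otimes_kk[H]$ contains a nilpotent element $y$ with $y^{q/p}\neq0$, we have $k'\not\subset k_0^{p/q}$.
\end{proof}

To prescribe the type, we have to find the diagrams of Lemma \ref{basic} inside $\Phi_\alpha$.

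\begin{lemma}\label{subsystem}
Let $\nu$ be dominant with centraliser $L$, and let $\alpha$ be critical for $L$. Then there is a Levi subgroup $G'\supset T$ of one of the types listed for $p$ in Lemma \ref{basic}, such that the simple root $\alpha'$ at the marked node satisfies $0<\langle\alpha',\nu\rangle\leq\langle\alpha,\nu\rangle$, and the other simple roots of $G'$ lie in $\Phi_L$.
\end{lemma}
\begin{proof}
We may assume that $\Phi=\Phi_\alpha$ is irreducible and that $L$ is attached to the node $i$. We look for a subsystem of the required type in which $\alpha'$ contains $\alpha_i$ with coefficient one. For $(F_4,3)$ coefficient two suffices, because $\alpha$ is long. Subsystems of type $B_3$, and subsystems of type $D_4$ or $E_6$ of a simply laced system, are automatically Levi subsystems. Nodes that already occur in Lemma \ref{basic} for the given $p$ need no argument.

In a simply laced diagram, replace the simple roots on the path from the branch node to $i$ by their sum. This shortens one leg and makes the sum the branch node. The new diagram contains $D_4$ unless $i$ is an end node. It contains $E_6$ for $(E_7,4)$, $(E_7,5)$, $(E_8,4)$, $(E_8,5)$ and $(E_8,6)$.

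The remaining cases are listed below. Roots are given by their coefficients, padded with zeros where necessary.
\[
\begin{array}{c|c|c|c|c}
p&\text{node}&\alpha'&\text{other simple roots}&G'\\ \hline
2&(B_r,i),\ 1<i<r&\alpha_i+\dots+\alpha_{r-1}&\alpha_{i-1},\alpha_r&B_3\\
2&(F_4,1)&(1120)&\alpha_2,\alpha_4&B_3\\
2&(F_4,2)&(0100)&\alpha_1,\alpha_3&B_3\\
2&(F_4,3)&(0120)&\alpha_1,\alpha_4&B_3\\
2&(E_6,2),(E_7,2),(E_8,2)&(011110)&\alpha_1,\alpha_4,\alpha_6&D_4\\
2&(E_7,1),(E_8,1)&(1112110)&\alpha_3,\alpha_5,\alpha_7&D_4\\
2&(E_8,8)&(11232211)&\alpha_2,\alpha_5,\alpha_7&D_4\\
3&(E_7,3),(E_8,3)&(0011100)&\alpha_1,\alpha_2,\alpha_4,\alpha_6,\alpha_7&E_6\\
3&(E_8,2),(E_8,7)&(01121110)&\alpha_1,\alpha_3,\alpha_5,\alpha_6,\alpha_8&E_6
\end{array}
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{strata}, part (2)]
Take $G'$ and $\alpha'$ as in Lemma \ref{subsystem}, and take the bundle of Lemma \ref{basic} for the adjoint group of $G'$. Assume that $g-1$ is sufficiently divisible, in terms of $G$ and $\nu$ only. Choose an effective divisor $\Delta$ of degree $(g-1)(1/p-\langle\alpha',\nu\rangle)$ and twist the bundle by $\lambda(\cO_C(\Delta))$. This replaces $\cV_1$ by $\cV_1(\Delta)$, which still has a nonzero section and has slope $-(g-1)\langle\alpha',\nu\rangle$.

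The degrees of $\Delta$ and of the vector bundles used in Lemma \ref{basic} are fixed rational multiples of $g-1$. So we may assume that the class of the bundle in the finite group $\pi_1(G'_{\rm ad})$ vanishes. The bundle then lifts to the corresponding Levi subgroup of the simply connected cover, and so defines a semistable $(G'\cap L)$-bundle. Twisting by a bundle under the central torus of $G'$, again using divisibility, we make its type equal to $(g-1)\nu$.

By Lemma \ref{levi}, the induced $P(\nu)$-bundle $\cP_P$ is a canonical reduction. It is induced from $G'\cap L$, so $\cP_P(\cg/\cp)$ has $\cV_1(\Delta)$ as a direct summand. Hence it has a nonzero section.
\end{proof}

\begin{remark}
Although the exponent of the field of definition is bounded, its degree is not bounded in terms of $G$. In Lemma \ref{basic}, twist by $\lambda(\cO_C(\Delta))$ with $\Delta$ effective of degree less than $\eps$. The bundle stays admissible, and $\dim\Lie(H)\geq h^0(\cO_C(\Delta))$. The twisting construction above then gives a field of definition of degree at least $p^{h^0(\cO_C(\Delta))}$. On hyperelliptic curves of large genus this is arbitrarily large.
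\end{remark}

\end{document}
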